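\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rd}{\mathrm{read}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Trivial Tail Does Not Imply Factor of IID on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a random $\{0,1\}$-labeling of the $d$-regular tree whose law is invariant
under all automorphisms. Suppose that its tail is trivial, so that distant
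labels reveal nothing about the labels near the root. Must the labeling be a
factor of i.i.d.? This question was posed by Lyons. For the free Ising model
the two properties are now known to have the same threshold.

We prove that the answer is negative for every $d\ge3$. Our example has a
strong form of non-reconstruction: the influence of the labels beyond distance
$\ell$ is exponentially small in $\ell$, except with doubly exponentially small
probability. Nevertheless it is at positive $\bar d$-distance from the class of
finitely dependent processes. The non-reconstruction estimate is modeled on the
one that Bhatnagar, Vera, Vigoda and Weitz proved for colorings. The
construction works on every infinite unimodular transitive graph and on every
countably infinite group. In particular, every countably infinite amenable
group has a non-Bernoulli action with completely positive entropy.
\end{abstract}

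\noindent\textbf{Key words.} Tail triviality, reconstruction, factor of i.i.d.,
completely positive entropy

\smallskip
\noindent\textbf{AMS subject classifications.} 60K35, 37A35, 37A50

\section{Introduction}

There are two common ways to say that a random labeling of an infinite graph has
no long-range order. One is that distant labels carry no information about
nearby ones. This is tail triviality. For Gibbs measures it is called
extremality, and for Markov chains on trees it is called non-reconstruction
\cite{EKPS}. The other is that the labeling can be computed from independent
random variables by a rule that treats all vertices alike. Such labelings, the
factors of i.i.d., are the infinite-volume counterpart of randomized local
algorithms \cite{Lyons}. It is natural to expect the first property to imply
the second. A related expectation, that non-reconstruction permits efficient
sampling, has guided work on random graphs; see \cite{GZ} for a recent result.

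Throughout, $G=(V,E)$ is an infinite connected vertex-transitive graph of finite
degree $d$, with a fixed vertex $o$. The main case is the $d$-regular tree
$T_d$. We write $B(x,r)$ for the ball of radius $r$ about $x$, and
$b(r)=|B(o,r)|$. A transitive group $\Gamma\le\Aut(G)$ is \emph{unimodular} if
\begin{equation}\label{eq:mtp}
\sum_{y\in V}F(o,y)=\sum_{y\in V}F(y,o)
\end{equation}
for every $F:V\times V\to[0,\infty]$ that is invariant under the diagonal action
of $\Gamma$. This holds for $\Aut(T_d)$, and for any finitely generated group
acting on its Cayley graph \cite[Chapter~8]{LP}. A \emph{process} is a random
element $Y$ of $\{0,1\}^V$. For a finite set $K\subset V$, let $\cF_\ell(K)$ be
the $\sigma$-field generated by the variables $Y_v$ with $\dist(v,K)>\ell$.

\begin{definition}
The process $Y$ has \emph{trivial tail} if every event in
$\bigcap_\ell\cF_\ell(\{o\})$ has probability $0$ or $1$. It is a
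\emph{$\Gamma$-factor of i.i.d.} if it has the law of $\Phi(U)$, where
$(U_v)_{v\in V}$ are independent and uniform on $[0,1]$, and $\Phi$ is
measurable and commutes with $\Gamma$. When no group is named, $\Gamma=\Aut(G)$.
The process is \emph{$D$-dependent} if its restrictions to any sets at pairwise
distance greater than $D$ are independent, and \emph{finitely dependent} if this
holds for some $D$.
\end{definition}

A factor of i.i.d.\ on $T_d$ need not have trivial tail, the invariant perfect
matching being an example \cite{LN,Lyons}. Lyons \cite[Section~2]{Lyons} posed
the opposite implication as an open problem: is every $\Aut(T_d)$-invariant
process with trivial tail a factor of i.i.d.? The free Ising model supports a
positive answer. Its tail is trivial exactly when $(d-1)\tanh^2\beta\le1$
\cite{BRZ}. Sly showed that it is not a factor of i.i.d.\ outside this range
(see \cite[Section~3]{Lyons}). Nam, Sly and Zhang \cite{NSZ} constructed a
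factor in part of the range, and a recent preprint \cite{OAI} constructs one in
all of it.

On $\mathbb Z$ the implication fails, by work of Ornstein \cite{Ornstein} and
Kalikow \cite{Kalikow}. Such examples pass to any group with an element of
infinite order, by placing independent copies on the cosets of a cyclic subgroup
\cite{DGRS,AB}. For a free group this gives a process on a regular tree. But
that process is not invariant under $\Aut(T_d)$, and the proof that it is not a
factor relies on a distinguished line of the tree.

We answer Lyons's question in the negative.

\begin{theorem}\label{th:tree}
For every $d\ge3$ there is an $\Aut(T_d)$-invariant $\{0,1\}$-valued process
that has trivial tail and is not a factor of i.i.d.
\end{theorem}

Both properties hold in a strong form, and on more general graphs.

\begin{theorem}\label{th:main}
Let $\alpha=1/1440$. For every $G$ there are constants $\eps>0$ and $\ell_0$,
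and an $\Aut(G)$-invariant process $Y$, with the following properties.
\begin{enumerate}[(i)]
\item For every finite $K\subset V$, every event $A$ determined by $Y_K$, and
every $\ell\ge\ell_0$,
\[
\Prob\Big[\,\big|\Prob[A\mid\cF_\ell(K)]-\Prob[A]\big|>|K|^2\,b(\ell)^{-\alpha}\Big]
\le e^{-b(\ell)^{\alpha}} .
\]
\item Let $\Gamma\le\Aut(G)$ be transitive and unimodular. Every
$\Gamma$-invariant coupling of $Y$ with a finitely dependent process $\hat Y$
satisfies $\Prob[Y_o\ne\hat Y_o]\ge\eps$.
\item Given all the other labels, $Y_o$ takes each value with probability at
least $\eps$. Moreover, $Y$ is a weak limit of factors of i.i.d.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:tree} follows from (i) and (ii) by standard arguments, given in
Section~\ref{sec:rest}. On $T_d$ we have $b(\ell)\ge(d-1)^\ell$, so (i) bounds
the influence exponentially and the failure probability doubly exponentially.
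We have not optimized the constants.

\begin{remark}[Relation to Earlier Work]
The estimate in (i) has the form that Bhatnagar, Vera, Vigoda and Weitz
\cite{BVVW} proved for $k$-colorings of the $\Delta$-ary tree with
$k>(1+\delta)\Delta/\ln\Delta$; see also \cite{Sly}. In their setting it implies
optimal mixing of a block dynamics, by \cite{MSW}. We borrow their term
``unbiasing'' and their split into good and bad data, and our proof resembles
theirs in two ways. The first is that a broadcast process can produce many disagreements and
still have little influence, because typical data are ``unbiasing'' even though
worst-case data are not. The second is that a recursively defined property has a
doubly exponential tail when each level costs a union bound and gains a large
power from independence.

The process that we broadcast is a variant of the split-word process of Vershik
\cite{Vershik} and Smorodinsky \cite{Smorodinsky}. Hierarchies of words that
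stay far apart under rearrangement also underlie the examples of Ornstein
\cite{Ornstein} and Feldman \cite{Feldman}. The letters of our process form a
generalized divide and color model in the sense of \cite{ST}. The new steps are
to place such a hierarchy on a graph without breaking any symmetry, and to find
an obstruction that survives when the hierarchy is hidden.

The usual obstructions on $T_d$ do not apply. Correlation bounds \cite{BSV} and
entropy inequalities \cite{BS} persist under weak limits, so $Y$ satisfies them
by (iii). Sly's criterion \cite[Section~3]{Lyons} applies only to processes with
a non-trivial tail.
\end{remark}

For a countable group $\Gamma$ acting on $V=\Gamma$ by left multiplication, the
tail is the intersection, over finite $K$, of the $\sigma$-fields generated by
$Y_{\Gamma\setminus K}$. An action of an amenable group has \emph{completely
positive entropy} if every non-trivial finite partition has positive entropy
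rate. Dooley, Golodets, Rudolph and Sinel'shchikov \cite{DGRS} constructed
non-Bernoulli actions with this property for amenable groups that contain an
element of infinite order. Our construction does not need such an element.

\begin{theorem}\label{th:groups}
Every countably infinite group $\Gamma$ carries an invariant $\{0,1\}$-valued
process that has trivial tail and is not a factor of any Bernoulli shift. If
$\Gamma$ is amenable, the process has completely positive entropy.
\end{theorem}

Our example is not a Markov chain, so it does not decide whether every invariant
finite-state Markov chain on $T_d$ with trivial tail is a factor of i.i.d. We
also do not know whether an invariant process on $T_d$ with trivial tail must be
a weak limit of factors of i.i.d.

\section{Outline of the proof and of the paper}

The process is defined in Section~\ref{sec:process}. Every vertex holds a word
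of each level $n$, and a word of level $n$ is a list of $L_n$ words of level
$n-1$. Each vertex obtains its word of level $n-1$ by copying a random entry of
the level-$n$ word held by a nearby vertex, its parent. Few vertices are
parents, so each entry is copied many times. Only the words of level $0$, which
are single letters, are written into $Y$.

The proof then has two parts. In Section~\ref{sec:unbiasing} we show that the
words of level $m$ have almost no influence on a fixed window. The window reads
only a few of their letters, at random positions. A constant word would
determine the result, but a typical word is unbiasing, and the exceptions have
probability exponentially small in a power of the word length. This gives
Theorem~\ref{th:main}(i).

In Section~\ref{sec:separation} we show that the same words have a large effect
in Hamming distance. Given any configuration, we define recursively when a word
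is \emph{familiar} at a vertex. All but a tiny fraction of words fail to be
familiar, whatever the configuration. On the other hand, if $\hat Y$ is close to
$Y$, then at every level the true words are usually familiar to $\hat Y$.
Because of the copying, the same word is then familiar at nine places that are
far from each other. For a finitely dependent $\hat Y$ these are nine
independent unlikely events, and the tail bound is strong enough to allow a
union bound over all words and places. This gives Theorem~\ref{th:main}(ii).

Section~\ref{sec:groups} proves Theorem~\ref{th:groups}. Several routine proofs
are deferred to Section~\ref{sec:rest}.

\section{Broadcasting words}\label{sec:process}

We first fix the parameters. Let $\sigma_i$ be the number of vertices at
distance exactly $i$ from $o$. For an integer $r_0$, put
\[
\cA=\prod_{i=1}^{r_0}\{0,1,\dots,\sigma_i\},\qquad q=|\cA|,\qquad N=b(3r_0).
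\]
The elements of $\cA$ are called \emph{letters}. A configuration
$\eta\in\{0,1\}^V$ displays at each vertex $x$ the letter
\[
\rd_x(\eta)=\Big(\sum_{v:\,\dist(v,x)=i}\eta_v\Big)_{i=1}^{r_0}.
\]

\begin{lemma}\label{lem:alphabet}
If $r_0$ is large enough, then $N\ge\max\{10^{10},d+1\}$ and $q\ge N^{48}$.
\end{lemma}

The proof is in Section~\ref{sec:rest}. Fix such an $r_0$, and set
$\eps=1/(20N^2)$ and $N_n=N^{12^n}$ for $n\ge0$. For $n\ge1$ let $r_n$ be the
least integer with $b(r_n)\ge N_{n-1}^{10}$, and put
\[
b_n=b(r_n),\qquad L_n=N_{n-1},\qquad \Lambda_n=L_1\cdots L_n,\qquad
R_n=3r_0+r_1+\dots+r_n .
\]
We also put $\Lambda_0=1$ and $R_0=3r_0$. Since $b(r+s)\le b(r)b(s)$ and
$b(1)=d+1\le N$, induction gives
\begin{equation}\label{eq:scales}
N_{n-1}^{10}\le b_n\le N_{n-1}^{11},\qquad b(R_n)\le N_n,\qquad
\Lambda_n\ge N_{n-1}\qquad(n\ge1).
\end{equation}

\paragraph{Labels and parents.}
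Every vertex $v$ receives labels $\xi_0(v)=(U_0(v),U_0'(v),Z(v))$ and
$\xi_n(v)=(U_n(v),J_n(v))$ for $n\ge1$. All these variables are independent. The
$U$'s are uniform on $[0,1]$, $J_n(v)$ is uniform on $[L_n]=\{1,\dots,L_n\}$,
and $Z(v)$ is Bernoulli with mean $\eps$. We write $\xi$ for the collection of
all labels, and $\xi_{\le m}$, $\xi_{>m}$ for those of the indicated levels. For
$n\ge1$, the \emph{parent} $\phi_n(y)$ of $y$ at level $n$ is the vertex of
$B(y,r_n)$ with the smallest label $U_n$.

\paragraph{Words.}
Let $I_0$ be a one-point set and $I_n=[L_n]\times I_{n-1}$, so that
$|I_n|=\Lambda_n$. The elements of $I_n$ are \emph{addresses}, and the
\emph{words} of level $n$ are the elements of $\cW_n=\cA^{I_n}$. We identify
$\cW_0$ with $\cA$. For $a\in\cW_n$ and $j\in[L_n]$, let
$a[j]=a(j,\cdot)\in\cW_{n-1}$.

A \emph{slot} of level $n$ is a pair $(x,\beta)\in V\times I_n$. Join each slot
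$(y,\beta)$ of level $n-1$ to the slot $(\phi_n(y),(J_n(y),\beta))$ of level
$n$. This defines a forest on the set of all slots. Given $\xi$, assign
independent uniform letters to the components of the forest. Let
$t_n(x)\in\cW_n$ be the word whose letter at address $\beta$ is that of the
component of $(x,\beta)$. Then
\begin{equation}\label{eq:copy}
t_{n-1}(y)=t_n(\phi_n(y))[J_n(y)]\qquad(y\in V,\ n\ge1).
\end{equation}

\paragraph{The process.}
Call $x$ a \emph{seed} if it has the smallest label $U_0$ in $B(x,2r_0)$. This
has probability
\[
\rho=1/b(2r_0)\ge1/N .
\]
The balls of radius $r_0$ about distinct seeds are disjoint. If $x$ is a seed
and $t_0(x)=(c_1,\dots,c_{r_0})$, then for each $i$ we set $Y^0_v=1$ at the
$c_i$ vertices at distance $i$ from $x$ that have the smallest labels $U_0'$.
All other vertices have $Y^0_v=0$. Thus
\begin{equation}\label{eq:read}
\rd_x(Y^0)=t_0(x)\quad\text{for every seed }x .
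\end{equation}
Finally, $Y_v=Y^0_v+Z(v)\bmod 2$. The joint law of $\xi$, the words and $Y$ is
$\Aut(G)$-invariant, since the construction refers only to distances and labels.

The \emph{ancestors} of a seed $x$ are $x_0=x$ and $x_n=\phi_n(x_{n-1})$. They
are determined by the $U$'s. The seed takes its letter from the level-$m$ slot
with vertex $x_m$ and address $(J_m(x_{m-1}),\dots,J_1(x_0))$. Given the $U$'s,
this address is uniform on $I_m$.

\begin{lemma}\label{lem:structure}
Let $m\ge0$, and regard $t_m$ as an array of letters indexed by $V\times I_m$.
\begin{enumerate}[(a)]
\item Distinct addresses of level $m$ never occur in the same component. For
each $x$, the word $t_m(x)$ is uniform on $\cW_m$ and independent of $\xi$.
\item The pair $(t_m,\xi_{>m})$ is independent of $\xi_{\le m}$. Given
$\xi_{>m}$, the columns $t_m(\cdot,\beta)$, $\beta\in I_m$, are independent.
\item $Y_v$ is a function of $t_m$ and the labels $\xi_{\le m}$ in $B(v,R_m)$.
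\end{enumerate}
\end{lemma}

\begin{proof}
Two slots of level $m$ lie in the same component exactly when their upward paths
meet. These paths depend only on $\xi_{>m}$, and each step keeps the old address
as a suffix of the new one. This gives (a) and (b). For (c), the labels $\xi_0$
in $B(v,3r_0)$ determine the seed within distance $r_0$ of $v$, if there is one,
and how its letter determines $Y_v$. Its ancestor $x_n$ lies within distance
$r_0+\dots+r_n$ of $v$, so its level-$m$ slot is determined by the labels in
$B(v,R_m)$.
\end{proof}

We will also need to know that parents are rare. This too is proved in
Section~\ref{sec:rest}.

\begin{lemma}\label{lem:sparse}
For $n\ge1$, $\Prob[o\in\phi_n(V)]\le2N_{n-1}^{-5}$.
\end{lemma}

\section{Unbiasing words}\label{sec:unbiasing}

In this section we prove parts (i) and (iii) of Theorem~\ref{th:main}. Fix a
level $m\ge1$, a set $K$ of size $k\ge1$, and an event $A$ determined by $Y_K$.
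For an array $\tau\in\cA^{V\times I_m}$, let $f(\tau)$ be the probability of $A$
when $t_m$ is replaced by $\tau$ and the labels $\xi_{\le m}$ are random. By
Lemma~\ref{lem:structure},
\[
f(t_m)=\Prob[A\mid t_m,\xi_{>m}].
\]
Call $\tau$ \emph{unbiasing} if $|f(\tau)-\Prob[A]|\le2k^2\Lambda_m^{-1/4}$.

\begin{lemma}\label{lem:unbiasing}
$\Prob[t_m\text{ is not unbiasing}]\le2e^{-2\sqrt{\Lambda_m}}$.
\end{lemma}

We first deduce the concentration estimate from this lemma.

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Let $\ell\ge\ell_0=2R_1$, and choose $m\ge1$ with $2R_m\le\ell<2R_{m+1}$. By
Lemma~\ref{lem:structure}(c), $Y_K$ is determined by $t_m$ and the labels
$\xi_{\le m}$ within distance $R_m$ of $K$. The variables generating
$\cF_\ell(K)$ are determined by $t_m$ and the remaining labels $\xi_{\le m}$.
The array and these two families of labels are independent. Hence
$\Prob[A\mid\cF_\ell(K)]=\E[f(t_m)\mid\cF_\ell(K)]$, and so
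\begin{equation}\label{eq:goodbad}
\big|\Prob[A\mid\cF_\ell(K)]-\Prob[A]\big|
\le2k^2\Lambda_m^{-1/4}+\Prob[t_m\text{ is not unbiasing}\mid\cF_\ell(K)].
\end{equation}
By Lemma~\ref{lem:unbiasing} and Markov's inequality, the last term exceeds
$\Lambda_m^{-1/4}$ with probability at most
$2\Lambda_m^{1/4}e^{-2\sqrt{\Lambda_m}}$. Since $\Lambda_m\ge10^{10}>3^{20}$, we
obtain
\[
\Prob\Big[\,\big|\Prob[A\mid\cF_\ell(K)]-\Prob[A]\big|>k^2\Lambda_m^{-1/5}\Big]
\le e^{-\Lambda_m^{1/5}} .
\]
Finally, \eqref{eq:scales} gives
$b(\ell)\le N_{m+1}^2=N_{m-1}^{288}\le\Lambda_m^{288}$, so
$\Lambda_m^{1/5}\ge b(\ell)^\alpha$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:unbiasing}}

Let $Y^{(m)}$ be the process obtained by giving independent uniform letters to
all slots of level $m$, and then proceeding as in the definition of $Y$. It is a
factor of i.i.d. We first show that the higher labels hardly affect the window.

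\begin{lemma}\label{lem:truncate}
Almost surely,
$\big|\Prob[Y\in A\mid\xi_{>m}]-\Prob[Y^{(m)}\in A]\big|\le k^2/(2\Lambda_m)$.
\end{lemma}

\begin{proof}
At most $k$ seeds lie within distance $r_0$ of $K$. Let $\mathcal B$ be the
event that two of them use distinct level-$m$ slots with the same address. It
depends only on $\xi_{\le m}$. Two such seeds have distinct ancestors at level
$m$, and hence at every lower level. Given the $U$'s, the addresses of two seeds
with distinct ancestors are independent and uniform. Therefore
$\Prob[\mathcal B]\le\binom k2/\Lambda_m$.

Outside $\mathcal B$, the distinct slots used by these seeds lie in distinct
components, by Lemma~\ref{lem:structure}(a). Then $Y_K$ and $Y^{(m)}_K$ have the
same conditional law given $\xi$. Averaging over $\xi_{\le m}$ proves the lemma.
\end{proof}

We use the bounded differences inequality \cite{McD}: if a function of $n$
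independent variables changes by at most $c$ when one variable is changed, then
it deviates from its mean by more than $\delta$ with probability at most
$2\exp(-2\delta^2/(nc^2))$.

Condition on $\xi_{>m}$, so that the $\Lambda_m$ columns of $t_m$ are
independent. Changing column $\beta$ can affect $Y_K$ only if one of the at most
$k$ relevant seeds has address $\beta$. This has probability at most
$k/\Lambda_m$, so $f$ changes by at most $k/\Lambda_m$. Taking
$\delta=k\Lambda_m^{-1/4}$ gives
\[
\Prob\Big[\,\big|f(t_m)-\Prob[A\mid\xi_{>m}]\big|>k\Lambda_m^{-1/4}\Big]
\le2e^{-2\sqrt{\Lambda_m}} .
\]
By Lemma~\ref{lem:truncate}, $|\Prob[A\mid\xi_{>m}]-\Prob[A]|\le k^2/\Lambda_m$.
This completes the proof of Lemma~\ref{lem:unbiasing}.

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
Given $Y^0$ and $(Z(v))_{v\ne o}$, the label $Y_o$ takes each value with
probability at least $\eps$, and these data determine all the other labels.
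Lemma~\ref{lem:truncate} shows that $Y^{(m)}$ converges weakly to $Y$.
\end{proof}

\section{Separation}\label{sec:separation}

In this section we prove Theorem~\ref{th:main}(ii). Fix a configuration
$\eta\in\{0,1\}^V$. For a vertex $x$ and a word $a\in\cW_n$, define the
\emph{match} $M^\eta_n(x,a)$ recursively by
\begin{equation}\label{eq:match}
M^\eta_0(x,a)=\ind\{a=\rd_x(\eta)\},\qquad
M^\eta_n(x,a)=\sum_{j=1}^{L_n}\ \max_{y\in B(x,r_n)}M^\eta_{n-1}(y,a[j]).
\end{equation}
It lies between $0$ and $\Lambda_n$, and it depends only on the restriction of
$\eta$ to $B(x,R_n)$. The definition commutes with automorphisms. It makes no
reference to the labels $\xi$, since it takes a maximum over all the places to
which an entry might have been copied. We say that $a$ is \emph{familiar} to
$\eta$ at $x$ if $M_n^\eta(x,a)\ge\Lambda_n/2$.

The first ingredient is that few words are familiar.

\begin{lemma}\label{lem:few}
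For every $\eta$, $x$ and $n$, the fraction of words in $\cW_n$ that are
familiar to $\eta$ at $x$ is at most $|\cW_n|^{-1/4}$.
\end{lemma}

Suppose now, for a contradiction, that $Y$ has a $\Gamma$-invariant coupling
with a $D$-dependent process $\hat Y$ such that $\Prob[Y_o\ne\hat Y_o]<\eps$.
Extend the coupling by sampling the labels and words from their conditional law
given $Y$, conditionally independently of $\hat Y$. Conditional laws are almost
surely unique, so the joint law is again $\Gamma$-invariant. Define weights by
\[
w_0(x)=\ind\{x\text{ is a seed}\},\qquad
w_n(x)=\sum_{y:\,\phi_n(y)=x}w_{n-1}(y).
\]
Thus $w_n(x)$ counts the seeds whose level-$n$ ancestor is $x$, and
$w_n(x)\le b(R_n)\le N_n$. By \eqref{eq:mtp}, any nonnegative random field $h$
that is jointly $\Gamma$-invariant with the labels satisfies
\begin{equation}\label{eq:transport}
\E\sum_{y:\,\phi_n(y)=o}h(y)=\E\,h(o).
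\end{equation}
In particular $\E\,w_n(o)=\rho$ for all $n$.

The second ingredient is that the true words remain familiar to $\hat Y$,
uniformly in the level.

\begin{lemma}\label{lem:true}
For every $n\ge0$,
\[
\E\big[w_n(o)\,\ind\{t_n(o)\text{ is familiar to $\hat Y$ at }o\}\big]\ge0.6\,\rho .
\]
\end{lemma}

We derive the contradiction from these two lemmas and prove them afterwards.

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Fix $n\ge1$. For $a\in\cW_n$, let $p_a$ be the probability that $a$ is familiar
to $\hat Y$ at a given vertex. By invariance it does not depend on the vertex.
Call $a$ \emph{rare} if $p_a\le|\cW_n|^{-1/8}$. This is a deterministic property
of $a$. By Lemma~\ref{lem:few} the average of $p_a$ over $\cW_n$ is at most
$|\cW_n|^{-1/4}$. So the fraction of words that are not rare is at most
$|\cW_n|^{-1/8}\le0.1$.

Call a vertex $y$ a \emph{witness} if $t_n(y)$ is rare and is familiar to
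$\hat Y$ at $y$. By Lemma~\ref{lem:structure}(a), $t_n(o)$ is uniform and
independent of $w_n(o)$. Hence
$\E[w_n(o)\ind\{t_n(o)\text{ is not rare}\}]\le0.1\rho$. Together with
Lemma~\ref{lem:true} and $w_n\le N_n$, this gives
\begin{equation}\label{eq:witness}
\Prob[o\text{ is a witness}]\ge\frac{\rho}{2N_n}\ge\frac1{2NN_n}.
\end{equation}

For $j\in[L_{n+1}]$, let $X_j$ be the number of witnesses $y$ with
$\phi_{n+1}(y)=o$ and $J_{n+1}(y)=j$. Put
\[
H=9\,b(2R_n+D)\le9\,b(D)N_n^2,
\]
and let $\cE$ be the event that $X_j\ge H$ for some $j$.

We claim that $\cE$ is very unlikely. By \eqref{eq:copy}, all the witnesses
counted by $X_j$ hold the same word $t_{n+1}(o)[j]$. If there are at least $H$
of them, we can greedily choose nine at pairwise distance greater than
$2R_n+D$. So on $\cE$ there are a rare word $a$ and nine such vertices in
$B(o,r_{n+1})$ at each of which $a$ is familiar to $\hat Y$. For a fixed word
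and fixed vertices these nine events are independent, because they depend on the
restrictions of $\hat Y$ to balls at pairwise distance greater than $D$. A union
bound gives
\begin{equation}\label{eq:nine}
\Prob[\cE]\le|\cW_n|\;b_{n+1}^9\;|\cW_n|^{-9/8}\le N_{n+1}^9\,q^{-\Lambda_n/8}.
\end{equation}

On the other hand, we always have
\[
\sum_jX_j\le HL_{n+1}\,\ind\{o\in\phi_{n+1}(V)\}+b_{n+1}\ind_{\cE}.
\]
By \eqref{eq:transport}, the expectation of the left side is the probability in
\eqref{eq:witness}. Using Lemma~\ref{lem:sparse}, \eqref{eq:nine} and
$L_{n+1}=N_n$, and multiplying by $N_n$, we find
\[
\frac1{2N}\le\frac{18\,b(D)}{N_n}+N_nN_{n+1}^{10}\,q^{-\Lambda_n/8}.
\]
Here $N_nN_{n+1}^{10}$ is a fixed power of $N_{n-1}$, while
$\Lambda_n\ge N_{n-1}$. The right side therefore tends to $0$ as $n\to\infty$,
which is the desired contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:few}}

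We use an exponential-moment recursion that resembles the recursion in \cite{BVVW}. Fix
$\eta$, let $a$ be uniform on $\cW_n$, and set
\[
\Psi_n=\sup_{x\in V}\ \E_a\big[q^{M_n^\eta(x,a)}\big].
\]
A uniform letter equals $\rd_x(\eta)$ with probability $1/q$, so $\Psi_0\le2$.
For $n\ge1$ the entries $a[j]$ are independent and uniform on $\cW_{n-1}$.
Bounding each maximum by a sum gives
\[
\E_a\big[q^{M_n^\eta(x,a)}\big]
=\prod_{j=1}^{L_n}\E_a\Big[\max_{y\in B(x,r_n)}q^{M_{n-1}^\eta(y,a[j])}\Big]
\le(b_n\Psi_{n-1})^{L_n}.
\]
Take logarithms and divide by $\Lambda_n=L_n\Lambda_{n-1}$. By
\eqref{eq:scales}, $\ln b_1\le11\ln N$, and for $i\ge2$ we have
$\ln b_i\le132\ln N_{i-2}$ and $\Lambda_{i-1}\ge N_{i-2}$. Since $N\ge10^{10}$,
\[
\frac{\ln\Psi_n}{\Lambda_n}\le\ln2+\sum_{i\ge1}\frac{\ln b_i}{\Lambda_{i-1}}
\le\ln2+11\ln N+132\sum_{i\ge0}\frac{\ln N_i}{N_i}\le12\ln N .
\]
Markov's inequality and Lemma~\ref{lem:alphabet} now give
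\[
\Prob_a\big[M_n^\eta(x,a)\ge\Lambda_n/2\big]
\le\big(N^{12}q^{-1/2}\big)^{\Lambda_n}\le q^{-\Lambda_n/4}=|\cW_n|^{-1/4}.
\]
This proves the lemma.

\subsection{Proof of Lemma~\ref{lem:true}}

Let $g_n(x)=M_n^{\hat Y}(x,t_n(x))/\Lambda_n\in[0,1]$. The errors of $\hat Y$
may depend on the labels and the words in an arbitrary way. We therefore follow
the weighted mean $\E[w_n(o)g_n(o)]$, and show that little of it is lost from
one level to the next.

At level $0$, we have $\Prob[Y^0_v\ne\hat Y_v]<2\eps$ for every $v$. By
\eqref{eq:read}, a seed $o$ has $g_0(o)=1$ unless $Y^0$ and $\hat Y$ differ
somewhere in $B(o,r_0)$. Hence
\begin{equation}\label{eq:base}
\E[w_0(o)g_0(o)]\ge\rho-2\eps N=\rho-\frac1{10N}\ge0.9\,\rho .
\end{equation}

Now let $n\ge1$. For $j\in[L_n]$ put
\[
u_j=\frac1{\Lambda_{n-1}}\max_{y\in B(o,r_n)}M_{n-1}^{\hat Y}(y,t_n(o)[j]),
\qquad
W_j=\sum_{y:\,\phi_n(y)=o,\ J_n(y)=j}w_{n-1}(y).
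\]
Then $0\le u_j\le1$, $g_n(o)=L_n^{-1}\sum_ju_j$ and $w_n(o)=\sum_jW_j$. If
$\phi_n(y)=o$ and $J_n(y)=j$, then $y\in B(o,r_n)$, and \eqref{eq:copy} gives
$g_{n-1}(y)\le u_j$. Therefore
\begin{equation}\label{eq:step}
\sum_{y:\,\phi_n(y)=o}w_{n-1}(y)g_{n-1}(y)\le\sum_jW_ju_j
\le w_n(o)g_n(o)+\sum_j\Big|W_j-\frac{w_n(o)}{L_n}\Big| .
\end{equation}

The last sum involves only the labels, and not $\hat Y$. Condition on all the
$U$'s. This fixes the parents and the weights, and leaves the $J_n(y)$
independent and uniform. Each $W_j$ then has mean $w_n(o)/L_n$ and variance at
most
\[
\frac1{L_n}\sum_{y:\,\phi_n(y)=o}w_{n-1}(y)^2\le\frac{N_{n-1}}{L_n}\,w_n(o)=w_n(o).
\]
So the conditional expectation of the last sum in \eqref{eq:step} is at most
$N_{n-1}\sqrt{w_n(o)}$. The weight $w_n(o)$ vanishes unless $o\in\phi_n(V)$. By
the Cauchy--Schwarz inequality, Lemma~\ref{lem:sparse} and $\rho\ge1/N_{n-1}$,
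\[
\E\sqrt{w_n(o)}\le\sqrt{2N_{n-1}^{-5}\,\rho}\le2\rho N_{n-1}^{-2}.
\]
Taking expectations in \eqref{eq:step} and using \eqref{eq:transport}, we get
\[
\E[w_n(o)g_n(o)]\ge\E[w_{n-1}(o)g_{n-1}(o)]-\frac{2\rho}{N_{n-1}} .
\]
These losses sum to at most $4\rho/N\le0.1\rho$. With \eqref{eq:base}, this
shows that $\E[w_n(o)g_n(o)]\ge0.8\rho$ for all $n$. Consequently
\[
\E\big[w_n(o)\ind\{g_n(o)<1/2\}\big]\le2\,\E\big[w_n(o)(1-g_n(o))\big]\le0.4\,\rho ,
\]
and the lemma follows.

\section{Entropy for amenable groups}\label{sec:groups}

We now prove Theorem~\ref{th:groups}. Let $\Gamma$ be a countably infinite group
with identity $o$, acting on $V=\Gamma$ by left multiplication. Then
\eqref{eq:mtp} holds. The group need not be finitely generated, so we replace
balls by translates of finite sets.

Choose a finite symmetric set $B_0\ni o$ so large that $N=|B_0|^3\ge10^{10}$ and
$2^{|B_0|}\ge N^{48}$. Define $\eps$, $N_n$, $L_n$ and $\Lambda_n$ as before.
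For $n\ge1$ choose a symmetric set $B_n\ni o$ whose size $b_n$ is $N_{n-1}^{10}$
or $N_{n-1}^{10}+1$. Put $P_n=B_0^3B_1\cdots B_n$, so that $|P_n|\le N_n$. We
make two changes to the construction.
\begin{itemize}
\item The set $xB_n$ replaces $B(x,r_n)$ in the definitions of parents and
matches.
\item The letters are $\cA=\{0,1\}^{B_0}$, and
$\rd_x(\eta)=(\eta_{xg})_{g\in B_0}$. A seed is a vertex $x$ with the smallest
label $U_0$ in $xB_0^2$. The sets $xB_0$ for distinct seeds are disjoint, and
each seed writes its letter on its set. Elsewhere $Y^0=0$.
\end{itemize}
We still have $\rho\ge1/N$ and \eqref{eq:read}. Now $Y_v$ is a function of $t_m$
and the labels $\xi_{\le m}$ in $vP_m$. The match $M_n^\eta(x,a)$ depends only
on the restriction of $\eta$ to $xP_n^{-1}$, and $w_n(x)\le|P_n|\le N_n$. With
these substitutions, Lemmas~\ref{lem:structure}, \ref{lem:sparse},
\ref{lem:unbiasing}, \ref{lem:few} and~\ref{lem:true} hold with the same proofs.

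Inequality \eqref{eq:goodbad} holds with $\cF_\ell(K)$ replaced by the
$\sigma$-field of the labels $Y_v$ outside the finite set $KP_mP_m^{-1}$. This
$\sigma$-field contains the tail. Letting $m\to\infty$ shows that the tail is
independent of every cylinder event, and hence is trivial.

Every Bernoulli shift is a factor of the one with base $[0,1]$. If $Y$ were a
factor of the latter, then, as in the proof of Theorem~\ref{th:tree} in the next
section, there would be a finite set $Q\ni o$ and a jointly invariant process
$\hat Y$ such that $\Prob[Y_o\ne\hat Y_o]<\eps$ and each $\hat Y_v$ depends only
on the i.i.d.\ variables in $vQ$. Level-$n$ matches for $\hat Y$ at different
vertices $y$ are then independent whenever the sets $yP_n^{-1}Q$ are pairwise
disjoint. Each such set meets at most $|Q|^2N_n^2$ sets of the same form, itself
included. So the proof of Theorem~\ref{th:main}(ii) applies with
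$H=9|Q|^2N_n^2$, and gives a contradiction.

It remains to consider the entropy. Write $\mathbf H$ for Shannon entropy. Let
$\psi$ be a finite-valued function of $Y$ with $\mathbf H(\psi)=4\delta>0$, and
let $\psi_x$ be its translate to $x\in\Gamma$. Approximate $\psi$ by a function
$\chi$ of finitely many labels $Y_K$, so that $\mathbf H(\chi\mid\psi)\le\delta$
and $\mathbf H(\chi)\ge3\delta$. Since the tail is trivial, there is a finite
$K'\supseteq K$ with $\mathbf H(\chi\mid Y_{\Gamma\setminus K'})\ge2\delta$.

Every finite $F\subset\Gamma$ has a subset $F'$ with $|F'|\ge|F|/|K'|^2$ such
that the sets $xK'$, $x\in F'$, are disjoint. The chain rule gives
$\mathbf H(\chi_x:x\in F')\ge2\delta|F'|$, and therefore
\[
\mathbf H(\psi_x:x\in F)\ge\mathbf H(\chi_x:x\in F')-|F'|\,\mathbf H(\chi\mid\psi)
\ge\frac{\delta}{|K'|^2}\,|F| .
\]
When $\Gamma$ is amenable, we let $F$ run through a F{\o}lner sequence and
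conclude that $\psi$ has positive entropy rate. This completes the proof of
Theorem~\ref{th:groups}.

\section{Remaining proofs}\label{sec:rest}

We begin with the deduction of Theorem~\ref{th:tree} from Theorem~\ref{th:main}.

\begin{proof}[Proof of Theorem~\ref{th:tree}]
Let $Y$ be the process of Theorem~\ref{th:main} on $T_d$, and let $A$ be an
event determined by $Y_K$ for a finite $K$. By reverse martingale convergence,
$\Prob[A\mid\cF_\ell(K)]$ converges to the conditional probability of $A$ given
the tail. By (i) the limit is $\Prob[A]$. The tail is thus independent of every
cylinder event, hence of itself, and so it is trivial.

Suppose that $Y=\Phi(U)$ is a factor of i.i.d. For $r\ge1$, let $\hat Y_v$ be
the indicator that $\Prob[Y_v=1\mid U_{B(v,r)}]>1/2$. Then $(Y,\hat Y)$ is
invariant and $\hat Y$ is $2r$-dependent. By martingale convergence,
$\Prob[Y_o\ne\hat Y_o]\to0$ as $r\to\infty$. This contradicts (ii).
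\end{proof}

We finish with the two lemmas from Section~\ref{sec:process}.

\begin{proof}[Proof of Lemma~\ref{lem:alphabet}]
The bound on $N$ holds for large $r_0$ because $G$ is infinite. Let
$s=\max_{1\le i\le r_0}\sigma_i$. Then $N\le b(r_0)^3\le((r_0+1)s)^3$, so it
suffices to prove
\[
\ln q\ge288\ln(r_0+1)\qquad\text{and}\qquad\ln q\ge288\ln s .
\]
Every $\sigma_i$ is positive, so $\ln q\ge r_0\ln2$. For large $r_0$ this gives
the first inequality, and also the second in the case $s\le d^{1152}$.

Suppose that $s>d^{1152}$. Since $\sigma_{i+1}\le d\sigma_i$ and $\sigma_0=1$,
the maximum is attained at an index $i>1152$. Each of the $576$ numbers
$\sigma_i,\sigma_{i-1},\dots,\sigma_{i-575}$ is at least $s/d^{576}\ge\sqrt s$.
Hence $q\ge s^{288}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $u=b_n^{-1/2}$. Only the $b_n$ vertices $y\in B(o,r_n)$ can have
$\phi_n(y)=o$, and for each of them
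\[
\Prob[\phi_n(y)=o,\ U_n(o)>u]=\int_u^1(1-z)^{b_n-1}\,dz=\frac{(1-u)^{b_n}}{b_n}.
\]
Therefore
$\Prob[o\in\phi_n(V)]\le u+e^{-ub_n}\le2b_n^{-1/2}\le2N_{n-1}^{-5}$.
\end{proof}

\end{document}
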